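\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\theenumi}{\roman{enumi}}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\Q{\mathbb Q}
\newcommand\C{\mathbb C}
\newcommand\T{\mathbb T}
\newcommand\cM{\mathcal M}
\newcommand\cA{\mathcal A}
\newcommand\ga{\alpha}
\newcommand\eps{\varepsilon}
\newcommand\ee{\mathrm e}
\newcommand\pr{\operatorname{pr}}
\newcommand\Res{\operatorname{Res}}
\newcommand\ord{\operatorname{ord}}

\begin{document}

\title{On the orbit closures of rational triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A triangle whose angles are rational multiples of $\pi$ unfolds to a
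translation surface. We determine the closure of the
$\mathrm{GL}_2^+(\R)$-orbit of this surface for all but finitely many
triangles. The answer was known for right and isosceles triangles, and for the
lattice triangles of Vorobets and Ward. We show that every other triangle of
sufficiently large denominator $n$ has the largest possible orbit closure. This
is a component of a stratum of Abelian differentials if $n$ is odd, and the
locus of double covers of a component of a stratum of quadratic differentials
if $n$ is even.
\end{abstract}

\maketitle

\section{Introduction}

Billiards in a rational polygon are usually studied by unfolding the table to a
translation surface, on which trajectories become straight lines; see Zemlyakov
and Katok~\cite{ZK}. Since the work of Veech~\cite{Veech} it has been clear
that much of the dynamics is governed by the closure of the
$\mathrm{GL}_2^+(\R)$-orbit of this surface. Eskin, Mirzakhani and
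Mohammadi~\cite{EM,EMM} proved that such closures are locally linear. Their
theorem does not say which closure belongs to a given polygon, and this is a
hard question even for triangles.

The case of a closed orbit, that is, of a \emph{lattice triangle}, has had the
most attention. Examples were found by Veech~\cite{Veech},
Vorobets~\cite{Vorobets}, Ward~\cite{Ward}, Kenyon and Smillie~\cite{KS} and
Hooper~\cite{Hooper}. The acute examples were classified in~\cite{KS,Puchta},
and those with an angle of at least $3\pi/4$ by Larsen, Norton and
Zykoski~\cite{LNZ}. Angdinata, Chen, Ono, Thorner, Zhang and Zhang~\cite{Paucity}
recently showed that almost no obtuse triangle is a lattice triangle.

Less is known when the orbit is not closed. Mirzakhani and Wright~\cite{MW},
who posed the problem of computing the orbit closure for every choice of
angles, found infinitely many triangles with dense orbit. Their method succeeds
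for at least 74 percent of the non-isosceles triangles of odd denominator below
$50$. Apisa~\cite{Apisa} solved the problem for right and isosceles triangles.
On the other hand, computations of Delecroix and R\"uth~\cite{DR} indicate that
a triangle can generate an orbit closure of a new kind. We shall show that only
finitely many triangles can do so.

We write $(a_1,a_2,a_3)$ for the triangle with angles $\pi\ga_i$, where
\[
 \ga_i=a_i/n,\qquad n=a_1+a_2+a_3,\qquad \gcd(a_1,a_2,a_3)=1.
\]
Let $(X,\omega)$ be its unfolding, and let $\cM$ be the closure of the orbit of
$(X,\omega)$ in its stratum, with no regular points marked. If $n$ is odd, let
$\cA$ be the component of the stratum containing $(X,\omega)$. If $n$ is even,
then $(X,\omega)$ is the canonical double cover of a quadratic differential.
In this case let $\cA$ consist of the double covers of all the quadratic
differentials in the same component of the same stratum. Always
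$\cM\subseteq\cA$, and we call the triangle \emph{dense} if $\cM=\cA$. Our aim
is to prove that, outside three known families, every triangle with $n$ large
is dense.

The arithmetic idea comes from the paper of Bollob\'as, Janson and
Riordan~\cite{BJR} on covering by translates. Their discrete Kronecker theorem
\cite[Lemma 7.7]{BJR} says that given residues modulo $n$ can be moved close to
any prescribed positions by multiplying by a \emph{unit}, unless they satisfy a
short linear relation. For us the residues are the $a_i$, and multiplication by
units is Galois conjugation. The geometric idea is that of Mirzakhani and
Wright~\cite{MW}, following McMullen~\cite{McM}: a non-zero derivative of the
period matrix prevents the cohomology from splitting. They differentiate once,
along the Teichm\"uller disc. We use every direction already known to be
tangent to $\cM$, so that the argument can be repeated, and we also use higher
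derivatives.

In Section~\ref{Schar} we state the result and encode $\cM$ by a set
$S\subseteq\Z_n$. The geometric and arithmetic tools are given in
Sections~\ref{Sglue} and~\ref{Smult}. In Section~\ref{Slarge} we show that a
triangle is dense as soon as $|S|=n^{1-o(1)}$, and in
Sections~\ref{Sasc}--\ref{Sfam} we prove that $S$ is this large. The version of
Kronecker's theorem that we need is proved in the appendix.

\section{Triangles and characters}\label{Schar}

\begin{theorem}\label{Tmain}
There is an $n_0$ such that every rational triangle of denominator $n\ge n_0$
is dense, unless it is right, isosceles, or the triangle $(1,2,n-3)$ with $n$
even.
\end{theorem}

The last of these families consists of lattice triangles~\cite{Vorobets,Ward},
and the first two are treated in~\cite{Apisa}. Thus $\cM$ is now known for all
but finitely many triangles. Some lower bound on $n$ is needed, as Hooper's
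lattice triangle $(1,4,7)$ shows. We have not computed $n_0$, and we do not
determine the finite set of exceptions.

\begin{remark}
By \cite[Theorem 2.12]{EMM}, the number of cylinders of length at most $L$ on a
surface of unit area grows like $cL^2$ in a Ces\`aro sense, where $c$ depends
only on the orbit closure. So, for the triangles in Theorem~\ref{Tmain}, bands
of periodic billiard trajectories are counted by the Siegel--Veech constant of
a generic surface in $\cA$.
\end{remark}

Regard $\ga=(\ga_1,\ga_2,\ga_3)$ as a point of order $n$ in the torus
\[
 \T=\{x\in(\R/\Z)^3:x_1+x_2+x_3=0\}.
\]
Let $\Delta\subset\T$ be the set of points represented by a positive vector
with sum $1$. We write $\|\cdot\|$ for the distance to the nearest integer,
$\|x\|=\max_i\|x_i\|$, and $|v|$ for the maximum norm of a real vector.

For $t\in\Z_n$, let $x(t)\in[0,1)^3$ represent $t\ga$. We call $t$
\emph{regular} if no $x_i(t)$ is zero, and \emph{admissible} if $n$ or $t$ is
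odd. Put $\Phi=\{t:t\ga\in\Delta\}$. If $t$ is regular, then exactly one of
$\pm t$ is in $\Phi$. Let $U$ be the group of units of $\Z_n$, and let $n_i$ be
the denominator of $\ga_i$.

We recall the usual description of the unfolding; see \cite[Section 6]{MW}. The
surface $X$ is the Riemann surface of $z^{\ga_1}(1-z)^{\ga_2}$, with the three
vertices lying over $0$, $1$ and $\infty$. Let $\sigma$ be the deck
transformation that multiplies this function by $\zeta=\exp(2\pi i/n)$. A
function, form or class has \emph{character} $t$ if $\sigma^*$ multiplies it by
$\zeta^t$. If the real vector $e$ has sum $1$ and represents $t\ga$, then
\[
 \theta_e=z^{e_1-1}(1-z)^{e_2-1}\,dz
\]
is a meromorphic form of character $t$. At the $i$th vertex it is a multiple of
$u^{e_i}(1+O(u))\,du/u$, where $u$ is $z$, $1-z$ or $1/z$. We have
$\omega=\theta_\ga$, and the forms $\theta_{x(t)}$ with $t\in\Phi$ are a basis
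of the holomorphic forms.

Let $\Sigma$ be the set of zeros of $\omega$, and let
$\pr:H^1(X,\Sigma)\to H^1(X)$ be the natural map, with complex coefficients.
The points over the $i$th vertex are in $\Sigma$ unless $a_i\mid n$. For
regular $t$, the eigenspaces of character $t$ in $H^1(X,\Sigma)$ and $H^1(X)$
are both lines. If $t$ is not regular, the second is zero. If moreover
$t\ne0$, then exactly one $x_i(t)$ vanishes, and the first is a line if
$a_i\nmid n$, and zero otherwise.

The general theory enters through the following result. For closed orbits its
last two parts are due to M\"oller~\cite{Mo1,Mo2}.

\begin{theorem}\label{Tknown}
The following hold near $(X,\omega)$.
\begin{enumerate}
\item \textup{\cite{EM,EMM}} In period coordinates, $\cM$ is a subspace
$T\subseteq H^1(X,\Sigma)$ defined over $\R$.
\item \textup{\cite{WrField}} Two Galois conjugates of $\pr(T)$ are either
equal or meet only in $0$.
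\item \textup{\cite{Fi1}} On each surface in $\cM$, each such conjugate is the
sum of its intersections with $H^{1,0}$ and $H^{0,1}$.
\item \textup{\cite{Fi2}} If a holomorphic form on a surface in $\cM$ has its
absolute class in $\pr(T)$, then its relative class is in $T$.
\end{enumerate}
\end{theorem}

In (i) one has in general a finite union of subspaces. However, the points
where several meet form a proper closed invariant subset of $\cM$, and this
cannot contain $(X,\omega)$. It follows also that the affine automorphism
$\sigma$ preserves $T$, so $T$ is a sum of eigenspaces.

Let $S$ be the set of characters occurring in $\pr(T)$. Its elements are
regular and admissible, $1\in S$, and $S=-S$. The Galois conjugates of $\pr(T)$
correspond to the sets $uS$ with $u\in U$, so any two of these sets are equal or
disjoint. Hence
\begin{equation}\label{H}
 H:=S\cap U=\{u\in U:uS\cap S\ne\emptyset\}
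\end{equation}
is a subgroup of $U$, and $HS=S$.

By a \emph{block} we mean either a conjugate of $\pr(T)$ or the symplectic
complement of the sum of all the conjugates. Part (iii) holds for every block.
For regular $s$ and $t$, write $s\sim t$ if their eigenspaces lie in the same
block. Then $t\sim-t$, and
\begin{equation}\label{ratio}
 t\in U,\quad s\sim t\quad\Longrightarrow\quad s/t\in S.
\end{equation}

\section{Cutting and regluing}\label{Sglue}

Our source of relations $s\sim t$ is the next lemma. Its proof uses a variation
of Schiffer's type, in which the complex structure is changed only near the
vertices. Inequalities between vectors are meant coordinatewise.

\begin{lemma}\label{Lchain}
Let $R\in1+S$, $t\in\Phi$, $y=x(t)$ and $m\ge1$. Let $P$ be a real vector with
sum $0$ representing $R\ga$, let $E$ be a vector of non-negative integers with
sum $2$, and put $z^{(j)}=E-y+jP$. Suppose that
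\begin{enumerate}
\item $z^{(j)}\ge0$ for $1\le j<m$, and $z^{(m)}>0$;
\item exactly one index $k$ satisfies both $E_k=0$ and
$y_k\notin\{l\ga_k:1\le l<m\}$.
\end{enumerate}
Then either $mR-t\sim t$, or $mR-t\sim jR-t$ for some $1\le j<m$ with
$jR-t\in\Phi$.
\end{lemma}

\begin{proof}
Let $\Sigma'\supseteq\Sigma$ be the set of all points over the vertices.
Suppose that a form $\eta$ is holomorphic off $\Sigma'$ and has a meromorphic
primitive $G$ near $\Sigma'$. Let $[\eta,G]\in H^1(X,\Sigma)$ be the class of
$\eta-d(\chi G)$, where $\chi$ is a cut-off function equal to $1$ near
$\Sigma'$. By Stokes' theorem, the pairing of this class with a form $\xi$
holomorphic off $\Sigma$ is a fixed non-zero multiple of
$\sum_{\Sigma'}\Res(G\xi)$. Near $\Sigma'$, let $w$ be the primitive of
$\omega$ vanishing on $\Sigma'$. All derivatives below are with respect to $w$.

The form $v=\theta_{\ga-P}$ has character $1-R\in S$. As this is regular,
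termwise integration in $u$ gives a primitive $V$ near $\Sigma'$ of the same
character, and $[v,V]\in T$. Let $X^\circ$ be the complement of small discs
about $\Sigma'$. For small $\eps\in\C$, give $X^\circ$ the form $\omega+\eps v$.
Glue the discs back, with their flat coordinate now called $W$, by the map
$W=w+\eps V$ on a collar. This gives a holomorphic family of translation
surfaces $X_\eps$ in the same stratum, with periods $[\omega]+\eps[v,V]$. Thus
$X_\eps\in\cM$.

Put $s=mR-t$, so that $x(s)=z^{(m)}$ and $s\in\Phi$, and let $B$ be the block
of $s$. By Theorem~\ref{Tknown}(iii), $\eta_0=\theta_{x(s)}$ extends to a
holomorphic family of holomorphic forms on the $X_\eps$ with absolute classes
in $B$. Write this family as $\sum\eps^j\eta_j$ on $X^\circ$, and as
$\sum\eps^j\,dF_j(W)$ on the discs, where the $F_j$ are holomorphic and vanish
at the centres. On the collars it has the primitive
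\begin{equation}\label{match}
 \sum_j\eps^jF_j(w+\eps V)=\sum_j\eps^jG_j,\qquad
 G_j=\sum_{l=0}^j\frac{V^l}{l!}F_{j-l}^{(l)}.
\end{equation}
So $\eta_j$ extends meromorphically to $X$, with primitive $G_j$ near
$\Sigma'$. The class $[\eta_j,G_j]$ is the coefficient of $\eps^j$ in the
relative class of the family, and hence $\pr[\eta_j,G_j]\in B$. The operator
$F\mapsto V^lF^{(l)}$ lowers characters by $lR$, and $B$ is $\sigma$-invariant.
We may therefore replace $\eta_j$, $F_j$ and $G_j$ by their components of
character $s-jR$.

Suppose that $1\le j\le m$ and $\eta_1=\dots=\eta_{j-1}=0$, so that
$G_1,\dots,G_{j-1}$ are locally constant. Solving $W=w+\eps V$ for $w$ by
Lagrange inversion, and comparing coefficients of $\eps^j$ in \eqref{match}, we
obtain
\begin{equation}\label{lagr}
 G_j=F_j-L_j,\qquad L_j=\frac{(-1)^j}{j!}\bigl(V^jF_0'\bigr)^{(j-1)}.
\end{equation}
Differentiation takes $u^f$ to a non-zero constant times
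$fu^{f-\ga_i}(1+O(u))$ at the $i$th vertex. Hence $L_j$ is $u^f$ times a power
series in $u$ there, where $f=z_i^{(m-j)}$, and the constant term of this
series is a non-zero multiple of
\begin{equation}\label{lead}
 \prod_{l=1}^{j-1}(f+l\ga_i).
\end{equation}

If $j<m$, then $f\ge0$ at every vertex, so $\eta_j$ is holomorphic. If it is
non-zero, then its character $(m-j)R-t$ lies in $\Phi$ and in the block of $s$,
and we are done. We may thus continue until $j=m$.

Take $\xi=\theta_y$. At the $i$th vertex, $L_m\xi$ is $u^{E_i}\,du/u$ times a
power series. It has no residue if $E_i\ge1$. If $E_i=0$, then $f=-y_i$, and
the residue is non-zero exactly when \eqref{lead} is. By (ii), only the $k$th
vertex contributes. The residues at the points over it are equal, since
$L_m\xi$ has character $0$. Thus $\sum\Res(G_m\xi)\ne0$, and $B$ contains a
non-zero class of character $s-mR=-t$.
\end{proof}

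\begin{corollary}\label{Cfirst}
If $s,t\in\Phi$ and $s+t\in1+S$, then $s\sim t$.
\end{corollary}

\begin{proof}
Take $m=1$, $E=(1,1,0)$ and $P=x(s)+x(t)-E$.
\end{proof}

\begin{remark}
The case $s+t=2$ of Corollary~\ref{Cfirst} is the criterion of Mirzakhani and
Wright \cite[Section 7]{MW}, on which \cite{LNZ} and \cite{Paucity} are also
based.
\end{remark}

\begin{example}
Condition (ii) is needed. For the lattice triangle $(1,2,n-3)$ with $4\mid n$
and $n$ large, take $R=m=2$, $t=1+n/2$, $P=(2,4,-6)/n$ and $E=(1,0,1)$. Then
(i) holds, but $y_2=\ga_2$. The conclusion would give $3\in S$, whereas
$S=\{\pm1\}$.
\end{example}

The same calculation detects relative periods.

\begin{lemma}\label{Lrel}
Suppose that $t\ne0$ is not regular, and that $s+t\in1+S$ for some
$s\in S\cap\Phi$. Then $T$ contains the eigenspace of character $-t$.
\end{lemma}

\begin{proof}
We may assume that this eigenspace is a line, so that $\xi=\theta_{x(t)}$ has
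simple poles, all in $\Sigma$. Follow the proof of Lemma~\ref{Lchain} with
$m=1$, $E=(1,1,0)$ and $P=x(s)+x(t)-E$. Now $B=\pr(T)$, so
$[\eta_1,G_1]\in T$ by Theorem~\ref{Tknown}(iv). As $F_1$ vanishes on
$\Sigma'$, we have $\sum\Res(G_1\xi)=-\sum\Res(L_1\xi)\ne0$.
\end{proof}

\section{Multiples of the angles}\label{Smult}

Suppose from now on that Theorem~\ref{Tmain} is false, and fix a sequence of
counterexamples with $n\to\infty$. All objects may depend on the term of the
sequence, and $n$ is always assumed to be large. We write $f\lesssim g$ if
$f\le n^{o(1)}g$, and call $f\ge0$ \emph{negligible} if $f\le n^{-c}$ for some
constant $c>0$. Along a subsequence, any given $f$ is either negligible or
$\gtrsim1$. We shall pass to such subsequences, and permute the vertices,
finitely many times without comment. We use the standard facts that $n$ has
$\lesssim1$ divisors and that $\varphi(d)\gtrsim d$ for $d\mid n$.

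Identify $\T$ with $(\R/\Z)^2$ by its first two coordinates. A \emph{relation}
is a vector $\lambda\in\Z^2$ with $\lambda\cdot\ga=0$ in $\R/\Z$. The relations
form a lattice of index $n$. If the shortest non-zero relation has length at
least $n^c$, put $\Gamma=\T$ and $\ell=1$. Otherwise it has length $\lesssim1$.
We then write it as $\ell\lambda_0$, with $\ell\ge1$ and $\lambda_0$ primitive,
and let $\Gamma$ be the circle $\ker\lambda_0$. Here $\lambda_0\cdot\ga$ has
order $\ell$, and relations not parallel to $\lambda_0$ have length
$\gtrsim n$.

In both cases $\ell\mid n$, $\ell\lesssim1$, and the coset $s\ga+\Gamma$
depends only on $s$ modulo $\ell$. Moreover, for some constant $c>0$,
\begin{equation}\label{gap}
 \text{every relation that does not vanish on $\Gamma$ has length at least $n^c$.}
\end{equation}

Here is our form of the discrete Kronecker theorem. It differs from
\cite[Lemma 7.7]{BJR} in counting the multipliers, in restricting them further,
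and in still applying when there is a short relation.

\begin{lemma}\label{LK}
Suppose that $\ell\mid q\mid n$ and $q\lesssim1$. Let $A\subseteq\Z_n$ be a
non-empty set of one of the following forms.
\begin{enumerate}
\item $A=\{s\equiv s_0\ (\mathrm{mod}\ q):s\in U,\ b-s\in U\}$, for some $s_0$
and $b$.
\item $A=r_0H'$, where $\gcd(r_0,n)\lesssim1$, and $H'$ is a subgroup of $U$
with $|H'|\gtrsim n$ whose elements are all $1$ modulo $q$.
\end{enumerate}
If $x$ lies in the coset of $\Gamma$ containing $A\ga$, and $\eps\gtrsim1$,
then $\|s\ga-x\|<\eps$ for $\gtrsim n$ elements $s\in A$.
\end{lemma}

The proof is in the appendix. Taking $b=0$ in (i) gives all the units in a
residue class.

We call $u\ga+\Gamma$, for $u\in U$, a \emph{unit coset}. A point of $\Delta$
is \emph{deep} if its three coordinates, taken in $(0,1)$, are $\gtrsim1$. We
call $\Gamma$ \emph{oblique} if no coordinate vanishes identically on it. In
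that case each coordinate is uniformly distributed on each coset. The function
\[
 \psi(x)=\{x_1\}+\{x_2\}+\{x_3\},
\]
which is $1$ on $\Delta$ and $2$ on $-\Delta$, then has mean $3/2$, so $\Delta$
occupies half of each coset. If instead $\Gamma=\{x_i=0\}$, then $\ell=n_i$, and
$x_i$ is a non-zero multiple of $1/\ell$ on each unit coset. In either case,
\emph{every unit coset contains a deep point}.

\section{$S$ large}\label{Slarge}

In this section we assume that $|S|\gtrsim n$. Then $\gtrsim n$ elements of $S$
have the same additive order. These lie in one orbit of $U$, so
$|H|\gtrsim n$ by \eqref{H}. Let $H_q$ be the subgroup of elements of $H$ that
are $1$ modulo $q$.

\begin{lemma}\label{Llink}
Let $q$ be as in Lemma~\ref{LK}, let $r_0\in S$ satisfy
$\gcd(r_0,n)\lesssim1$, and let $s_0,t_0$ be units modulo $q$ with sum $1+r_0$.
Then there are $\gtrsim n^2$ pairs $s,t\in U\cap\Phi$ with
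$s+t-1\in r_0H$ and $(s,t)\equiv(s_0,t_0)$ modulo $q$. For each of them,
$s/t\in H$.
\end{lemma}

\begin{proof}
Choose deep points $x\in s_0\ga+\Gamma$ and $y\in t_0\ga+\Gamma$, and let
$\eps\gtrsim1$ be a tenth of their smallest coordinate. By Lemma~\ref{LK}(ii),
there are $\gtrsim n$ elements $r\in r_0H_q$ with $\|(1+r)\ga-x-y\|<\eps$. For
each such $r$, apply Lemma~\ref{LK}(i) with $b=1+r$. The set $A$ is non-empty
by the Chinese Remainder Theorem, since $b$ is even when $n$ is. We obtain
$\gtrsim n$ pairs of units $s$ and $t=b-s$ with $\|s\ga-x\|<\eps$ and
$\|t\ga-y\|<2\eps$. The last assertion follows from Corollary~\ref{Cfirst} and
\eqref{ratio}.
\end{proof}

\begin{lemma}\label{L12}
Either $H=U$, or $12\mid n$ and $H=\{u\in U:u\equiv\pm1\pmod{12}\}$.
\end{lemma}

\begin{proof}
Let $\chi$ be a Dirichlet character modulo $n$ that is trivial on $H$, let $d$
be its conductor, and put $f=\chi1_\Phi$. Every non-zero term of
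\[
 \sum_{s,t}f(s)\overline{f(t)}\,1_H(s+t-1)
\]
equals $1$, by Corollary~\ref{Cfirst}. So the sum is $\gtrsim n^2$, by
Lemma~\ref{Llink} with $r_0=s_0=t_0=1$. On the other hand, Parseval's identity
bounds it by $n\max|\widehat f|$, where $\widehat f$ is the unnormalized
Fourier transform. Now $f(s)=\chi(s)(2-\psi(s\ga))$, and the coefficients in the
Fourier expansion of $s\mapsto\psi(s\ga)$ have total modulus $O(\log n)$. The
estimate \eqref{gauss} for Gauss sums therefore gives
$|\widehat f|\lesssim nd^{-1/2}$. Hence $d\lesssim1$.

We may now apply Lemma~\ref{Llink} with $q=\operatorname{lcm}(d,\ell)$ and
$r_0=1$. Regarding $\chi$ as a character modulo $q$, we find that
$\chi(s_0)=\chi(2-s_0)$ whenever both arguments are units. Let $\chi_p$ be the
component of $\chi$ at a prime $p\mid q$. Let $h$ be an integer with
$h\not\equiv0,-1\pmod p$ if $p$ is odd, and $h\equiv1\pmod4$ if $p=2$. Take
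$s_0$ equal to $2/(1+h)$ at $p$, and to $1$ at the other primes. Then
$2-s_0=hs_0$ at $p$, so $\chi_p(h)=1$. For $p\ge5$ such $h$ make up more than
half of the units, so $\chi_p$ is trivial. Thus $d\mid12$. As $\chi(-1)=1$,
either $\chi$ is trivial or its kernel is $\pm1$ modulo $12$.
\end{proof}

\begin{theorem}\label{Tlarge}
If $|S|\gtrsim n$, then the triangle is dense.
\end{theorem}

\begin{proof}
We first claim that
\begin{equation}\label{reach}
 \text{for each admissible $t$ there is an $s\in U\cap\Phi$ with $s+t-1\in H$.}
\end{equation}
By the Chinese Remainder Theorem, there is an $s_0$ such that $s_0$ and
$r=s_0+t-1$ are both units. If $12\mid n$, we may prescribe either odd value of
$r$ modulo $4$, and so arrange that $r\equiv\pm1\pmod{12}$. Apply
Lemma~\ref{LK}(i) at a deep point, with $b=1-t$ and
$q=\operatorname{lcm}(\ell,\gcd(12,n))$. By Lemma~\ref{L12}, this gives
\eqref{reach}. Using Corollary~\ref{Cfirst} for $t$ or $-t$, we see that every
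regular admissible $t$ lies in $US$.

Next we exclude the second alternative in Lemma~\ref{L12}. Suppose that it
holds, and that $3$ is regular. Then $S$ contains some $r_0\in3U$, and changing
sign we may take $r_0\equiv3\pmod{12}$. Choose units $s_0,t_0$ modulo
$\operatorname{lcm}(\ell,12)$ with sum $1+r_0$. Modulo $12$ they must be $5$ and
$11$, which contradicts Lemma~\ref{Llink}.

Suppose instead that $3$ is not regular, say $\ga_3\in\{1/3,2/3\}$. Then
$\Gamma=\{x_3=0\}$ and $\ell=3$. Let $y^*$ be a deep point with
$y^*_3=1-\ga_3$. By Lemma~\ref{LK}(ii), there is an $R\in1+H_{12}$ such that
$R\ga$ has a representative $P$ close to $y^*-(\frac12,\frac12,0)$. By
Lemma~\ref{LK}(i), there is a unit $t\equiv11\pmod{12}$ such that $2R-t$ is a
unit and $y=x(t)$ is close to $y^*$. Here `close' means within a tenth of the
least coordinate of $y^*$, and $P_3=y_3=1-\ga_3$ exactly.

Apply Lemma~\ref{Lchain} with $m=2$ and $E=(1,1,0)$. The vector $z^{(1)}$ is
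near $(\frac12,\frac12,0)$, with last coordinate $0$, so $R-t$ is not regular.
Also $z^{(2)}>0$ and $y_3\ne\ga_3$. Thus $2R-t\sim t$, although
$2R-t\equiv5\pmod{12}$. This is again a contradiction.

Hence $H=U$, and $S$ consists of all the regular admissible residues. If $n$ is
even, then \eqref{reach} and Lemma~\ref{Lrel} show that $T$ contains every
eigenspace of odd character. These span the $(-1)$-eigenspace of
$\sigma^{n/2}$, which is the tangent space of $\cA$. So $\cM=\cA$.

If $n$ is odd, then $\pr(T)=H^1(X)$. By \cite[Theorem 1.1]{MW}, an orbit
closure with this property is a component of a stratum or a locus of
hyperelliptic surfaces. A hyperelliptic involution of $X$ would commute with
$\sigma$ and negate $\omega$. It would thus induce an automorphism of the sphere
$X/\langle\sigma\rangle$ preserving the flat metric. The three cone angles are
distinct, so this automorphism would be trivial. The involution would then be a
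power of $\sigma$, which has odd order. So once more $\cM=\cA$.
\end{proof}

\section{Many ascents}\label{Sasc}

Call a unit $s$ an \emph{ascent} of $R$ if $s$ and $R-s$ both lie in $\Phi$. By
Corollary~\ref{Cfirst} and \eqref{ratio},
\begin{equation}\label{asc}
 \text{if $R\in1+S$ and $s$ is an ascent of $R$, then $R/s\in1+S$.}
\end{equation}
In particular, $|S|\gtrsim n$ if some $R\in1+S$ with $\gcd(R,n)\lesssim1$ has
$\gtrsim n$ ascents. By Lemma~\ref{LK}, $R$ has this many ascents whenever some
unit coset contains a point $x$ with both $x$ and $R\ga-x$ deep.

\begin{lemma}\label{Ledge}
If $\Gamma$ is not oblique, then $|S|\gtrsim n$.
\end{lemma}

\begin{proof}
Let $\Gamma=\{x_3=0\}$. As the triangle is not right, $\ell=n_3\ge3$ and
$\{2\ga_3\}=N/\ell$ with $1\le N<\ell$. Consider the unit coset $x_3=1/\ell$.
If $N\ge2$, then the conditions $x\in\Delta$ and $2\ga-x\in\Delta$ define arcs
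of measures $1-1/\ell$ and $1-(N-1)/\ell$. They overlap in measure at least
$1/\ell$, so $2$ has $\gtrsim n$ ascents.

Suppose that $N=1$, so $\ga_3=(\ell+1)/(2\ell)$, and let $\ga_1<\ga_2$. If
$\ga_1\gtrsim1$, we may take $R=2$ and $x=\ga$. Otherwise $\ga_1$ is
negligible. There are $\gtrsim n$ units $t$ for which $y=x(t)$ has
$y_3=1/\ell$ and $|y_1-\frac12|<\frac1{12}$. For these we apply
Lemma~\ref{Lchain} with $R=m=2$, $E=(1,1,0)$ and
$P=(2\ga_1,-2\ga_1-1/\ell,1/\ell)$. We have $y_3\ne\ga_3$, and
\begin{align*}
 z^{(1)}&=(1-y_1+2\ga_1,\ y_1-2\ga_1,\ 0),\\
 z^{(2)}&=(1-y_1+4\ga_1,\ y_1-4\ga_1-1/\ell,\ 1/\ell).
\end{align*}
Hence $4-t\sim t$,so $4/t-1\in S$ for all these $t$.
\end{proof}

Assume from now on that $\Gamma$ is oblique. By \eqref{gap}, every $n_i$ is
then at least $n^c$. Call the triangle \emph{special} if, after relabelling,
$\ga_3=\ga_2+\frac12$. In that case $n=2a_1+4a_2$, $\gcd(a_1,a_2)=1$ and
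$\ell=2$. The only unit coset is $x_3=x_2+\frac12$, and on it
\begin{equation}\label{special}
 x\in\Delta\quad\Longleftrightarrow\quad 0<\{x_1\}<\tfrac12.
\end{equation}
Put $\langle R\rangle=\|R\ga_1\|$ for special triangles, and
$\langle R\rangle=\|R\ga\|$ for all others.

\begin{lemma}\label{Lmany}
If $R\in1+S$ and $\langle R\rangle\gtrsim1$, then $R$ has $\gtrsim n$ ascents.
\end{lemma}

\begin{proof}
Put $P=R\ga$. It suffices to find a unit coset in which
$\Delta\cap(P-\Delta)$ has measure $\gtrsim1$. Indeed, the points where some
coordinate of $x$ or $P-x$ is within $\eps$ of $0$ have measure at most
$12\eps$. For special triangles $R$ is even, and the measure is $\|P_1\|$ by
\eqref{special}.

In general, since $\Delta$ occupies half of every coset, the measure is half
the mean square of $D(x)=\psi(x)-\psi(x-P)$. Write $\ee(\tau)=\exp(2\pi i\tau)$,
and recall the Fourier series
$\{\tau\}=\frac12-\sum_{k\ne0}\ee(k\tau)/(2\pi ik)$. If $\Gamma=\T$, then $D$
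has Fourier coefficients of modulus $|1-\ee(P_i)|/2\pi$ for each $i$, and we
are done. Otherwise, parametrize a coset as $x^*+\tau\gamma$, where $\gamma$ is
a primitive integer vector with sum $0$ and no zero entry.

Suppose that $|\gamma_1|<|\gamma_2|<|\gamma_3|$. Only the first coordinate
contributes to $D$ at frequency $\gamma_1$, so we are done if
$\|P_1\|\gtrsim1$. If $\|P_1\|$ is negligible, then so is the mean square of
$\{x_1\}-\{x_1-P_1\}$, and $\|P_2\|\gtrsim1$. We then use frequency $\gamma_2$,
to which the third coordinate does not contribute.

There remains $\gamma=(-2,1,1)$. Here $\kappa=\ga_3-\ga_2$ has order $\ell$,
and $\ell\ge3$ since the triangle is neither isosceles nor special. On the
cosets $\pm\ga+\Gamma$, the coefficient at frequency $1$ has modulus
\[
 \frac1{2\pi}\bigl|1-\ee(-P_2)+\ee(\pm\kappa)(1-\ee(-P_3))\bigr|.
\]
As $|\ee(\kappa)-\ee(-\kappa)|\gtrsim1$, these cannot both be negligible unless
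$\|P\|$ is.
\end{proof}

\begin{lemma}\label{Llong}
If $\langle R\rangle\gtrsim1$ for some $R\in1+S$, then $|S|\gtrsim n$.
\end{lemma}

\begin{proof}
This is clear if $\langle2\rangle\gtrsim1$, so let $\langle2\rangle$ be
negligible. For any $K\ge1$, the number of $s$ with $\gcd(2s-R,n)>K$ is at most
$\sum_{d\mid n,\,d>K}2n/d\lesssim n/K$. Also, at most $2n/K$ units $s$ satisfy
$\langle R/s\rangle<1/K$, as one sees by considering a coordinate at which
$\langle R\rangle$ is attained. So for a suitable $K\lesssim1$, some ascent $s$
of $R$ has neither property.

Put $R'=2-R/s$. Then $R'\in1+S$, by \eqref{asc} and because $S=-S$. Moreover
$\langle R'\rangle\gtrsim1$ and $\gcd(R',n)\le K$. Apply Lemma~\ref{Lmany} to
$R'$.
\end{proof}

\section{Thin triangles}\label{Sthin}

Our counterexamples are not dense. By Theorem~\ref{Tlarge} and
Lemmas~\ref{Ledge} and~\ref{Llong}, we may therefore assume that
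\begin{equation}\label{thin}
 \max_{R\in1+S}\langle R\rangle\quad\text{is negligible.}
\end{equation}
It follows, in the special case too, that $\|2R\ga\|$ is uniformly negligible
for $R\in1+S$. A point of $\T$ of negligible norm has a unique \emph{small
representative}, that is, a real vector of negligible norm representing it.

Put $L=(\log n)^2$, and let $\Pi$ be the set of primes $p\le L$ not dividing
$n$. By Chebyshev's estimate, $|\Pi|/\log n\to\infty$.

\begin{lemma}\label{Lsmall}
Assume \eqref{thin}.
\begin{enumerate}
\item If $r\in S$ and $jr=j'$ in $\Z_n$, where $j\ne0$ and $j'$ are integers of
size $\lesssim1$, then $|j|=|j'|$.
\item If $R\in1+S$, $2R\ne0$ and $t\in U$, then $pt$ is an ascent of $R$ for at
most $\log_2n$ primes $p\in\Pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) First we show that $r$ is a unit. Otherwise some odd prime $p$ divides both
$r$ and $n$. Choose $i$ with $p\nmid a_i$. Of the two residues $k$ with
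$2ka_i\equiv\pm(p-1)/2\pmod p$, at least one makes $u=1+kn/p$ a unit. Since
$ur=r$, we have $u\in H$. But $\|2(1-u)\ga\|\ge1/3$, a contradiction.

Thus $\pm r^k\in S$ for all $k$. Since $4r^k=2(1+r^k)-2(1-r^k)$, the non-zero
point $4r^k\ga$ has a small representative $v_k$. By uniqueness,
$jv_{k+1}=j'v_k$. The sequence $(v_k)$ is periodic, so $|j|=|j'|$.

(ii) For each such $p$, \eqref{asc} shows that $(2R/pt)\ga$ has a small
representative $v_p$. Then $pv_p$ is the small representative $v\ne0$ of
$(2R/t)\ga$. So all these primes divide the integer vector $nv$, and
$|nv|<n$.
\end{proof}

Fix a vertex $i$, and write $\{2\ga_i\}=N/n_i$ and $g=n/n_i=\gcd(a_i,n)$. By a
\emph{lift} we mean a unit $t$ with $x_i(t)=1/n_i$. There are
$\varphi(n)/\varphi(n_i)\ge\varphi(g)$ lifts, and each satisfies $gNt=2g$. For
$r=2m/t-1$ this gives $2gr=2g(mN-1)$. Hence, by Lemma~\ref{Lsmall}(i), if
$g,N\lesssim1$ and $m\in\{1,2,3\}$, then for every lift $t$,
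\begin{equation}\label{mN}
 2m-t\sim t\quad\Longrightarrow\quad mN=2.
\end{equation}

\begin{remark}
These units were used by Larsen, Norton and Zykoski~\cite{LNZ}, who found that
the numerators $1$, $2$ and $4$ are the troublesome ones. They also identified
the angles $(\ell+1)\pi/(2\ell)$ of Lemma~\ref{Ledge}, and some of the special
triangles, as obstacles to the criterion of~\cite{MW}.
\end{remark}

If $\|2\ga\|$ is negligible, then $\ga$ is close to $(0,0,1)$ or to
$(0,\frac12,\frac12)$, after relabelling. In the second case we call the
triangle \emph{nearly right}.

\begin{lemma}\label{Lthin}
Suppose that $\|2\ga\|$ is negligible. Then the triangle is not both obtuse and
nearly right. Moreover, if $\ga_i$ is negligible, then $a_i\mid n$ and
$a_i\in\{1,2,4\}$.
\end{lemma}

\begin{proof}
Let $P$ be the small representative of $2\ga$, and put $\rho=|P|$. It has two
positive entries if the triangle is obtuse, and two negative entries if it is
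acute. If the triangle is obtuse and nearly right, let $i$ be the obtuse vertex
and put $m=3$. Otherwise, let $i$ be any vertex with $\ga_i$ negligible, and put
$m=1$; here $N=2a_i/g\ge2$. In both cases $P_i=N/n_i>0$.

Call a unit $t$ \emph{far} if $\|t\ga\|>10\rho$. If $t$ is far and
$x_i(t)\le P_i$, then the other coordinates of $x(t)$ lie in
$(9\rho,1-9\rho)$, so $t\in\Phi$. If $x_i(t)<P_i$, then likewise $2-t\in\Phi$,
and $t$ is an ascent of $2$. We claim that
\begin{equation}\label{far}
 2m-t\sim t\quad\text{for every far lift $t$.}
\end{equation}
For $m=1$ this follows from Corollary~\ref{Cfirst}. For $m=3$, take $R=2$, and
let $E$ be $0$ at $i$ and $1$ elsewhere. Since $x_i(t)<\ga_i$,
Lemma~\ref{Lchain} applies with orders $2$ and $3$, and also with order $1$ if
$2-t\in\Phi$. Using these in increasing order gives \eqref{far}.

Next we show that $g\lesssim1$. The multiples of $n_i\ga$ form the subgroup $K$
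of order $g$ of the circle $x_i=0$. A coset of $K$ has at most $2\eps g+1$
points of norm at most $\eps$. The points $t\ga$, for lifts $t$, lie in one
coset. So if $1/g$ is negligible, there are $\gtrsim g$ far lifts. For these,
the points $(4m/t)\ga$ also lie in one coset of $K$, and take $\gtrsim g$
values. All have negligible norm, by \eqref{far} and \eqref{thin}. This is
impossible, so $g\lesssim1$.

We now show that $m=1$ and $N=2$.

\emph{Case 1: some lift $t$ has $\|t\ga\|\gtrsim1$.} If $pt$ and $p't$ both
failed to be far, for distinct $p,p'\in\Pi$, then B\'ezout's identity would give
$\|t\ga\|\le20L\rho$. So if $N>L$, all but at most one of the $pt$ are ascents
of $2$, contrary to Lemma~\ref{Lsmall}(ii). Thus $N\le L$, and \eqref{far} and
\eqref{mN} give $mN=2$.

\emph{Case 2: $\|t\ga\|$ is negligible for all lifts $t$.} Distinct points of a
coset of $K$ are at least $1/g$ apart. Hence there is just one lift $t$, and
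$g\le2$. Let $v$ be the small representative of $t\ga$. Then $Nv-P$ represents
a point of $K$.

Suppose that $Nv\ne P$, so that $N|v|\ge1/3$. Fix a prime in $\Pi$, and let
$k\ge1$ be its least power with $k|v|>10\rho$. Then $kL|v|$ is negligible, and
so $kL<N$. Thus $pkt$ is far, and an ascent of $2$, for every $p\in\Pi$. This
contradicts Lemma~\ref{Lsmall}(ii).

Hence $Nv=P$ and $Nt=2$. If the triangle were acute, the integer vector $nv$
would have one entry $g\le2$ and two negative entries. It would then be
$(2,-1,-1)$, and the triangle would be isosceles. So the triangle is obtuse,
and $kt\in\Phi$ for $1\le k\le N$. Lemma~\ref{Lsmall}(ii) now gives $N\le L$.
If $N\ge2$, then $t$ is an ascent of $2$, and $N=2$ by \eqref{mN}.

It remains to exclude $m=3$ with $N\in\{1,2\}$. Label the vertices so that
$\ga_1$ is negligible and $i=3$. Apply Lemma~\ref{Lchain} with $R=2$, order
$m'=4-N$ and $E=(0,2,0)$. Here
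\[
 y=(0,1,0)+v,\qquad z^{(j)}=(0,1,0)+(jN-1)v.
\]
We have $y_1=2\ga_1/N=(m'-1)\ga_1$ and $y_3<\ga_3$, so the hypotheses hold. For
$1\le j<m'$, the residue $2j-t$ is $0$ or $t$. Hence $2m'-t\sim t$, which
contradicts \eqref{mN} as $m'N\ge3$.

This proves that $m=1$, which is the first assertion, and that $a_i=g$ divides
$n$. The triangle is not special, since it would then be obtuse and nearly
right. The lifts are now the units congruent to $1$ modulo $n_i$. If a lift $t$
is far, then $(2/t-2)\ga$ has negligible norm, by \eqref{far} and \eqref{thin}.
If not, then $(2t-2)\ga$ does. Both points lie in $K$, so $2t=2$ in either
case. An odd prime $p\mid g$ would give a lift $1+kn/p$ with $2t\ne2$. Thus $g$
is a power of $2$ with $\varphi(g)\le2$.
\end{proof}

\begin{lemma}\label{Llist}
Our counterexamples have $n$ even, and are of one of the forms
\begin{equation}\label{list}
 (1,4,n-5),\qquad (4,\tfrac n2-3,\tfrac n2-1),\qquad (1,b,3b+1),
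\end{equation}
where $4\mid n$ in the first two cases.
\end{lemma}

\begin{proof}
Suppose first that $\|2\ga\|$ is negligible. Near $(0,0,1)$, the numbers $a_1$
and $a_2$ are distinct coprime divisors of $n$ in $\{1,2,4\}$. This gives the
first form, or the family excluded in Theorem~\ref{Tmain}. A nearly right
triangle is acute and scalene, with $a_1\in\{1,2,4\}$ dividing $n$. This forces
the second form.

Otherwise, as $\langle2\rangle$ is negligible, the triangle is special and
$\ga_1$ is negligible. Take $i=1$, so that $g=\gcd(a_1,4)$ and $N=2a_1/g$. Let
$t$ be a lift. By \eqref{special}, $kt$ is an ascent of $2$ whenever
$1\le k<N$ and $k$ is coprime to $n$. As before, $N\le L$, and then $N=2$. So
$a_1\in\{1,2,4\}$, and $a_1=1$ gives the third form.

If $a_1$ is even, then $4\mid n$, and $t=1+n/2$ is a lift with
$y=(\ga_1,\ga_3,\ga_2)$. Apply Lemma~\ref{Lchain} with $R=m=2$, $E=(0,2,0)$ and
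$P=2y-E$. Then $z^{(1)}=y$, and $z^{(2)}=3y-E>0$ because $\ga_3$ is near $3/4$.
Also $y_1=\ga_1$, $y_3\ne\ga_3$ and $2-t=t$. Hence $4-t\sim t$, contrary to
\eqref{mN}.
\end{proof}

\section{Three families}\label{Sfam}

For the last family in \eqref{list} we look at the surface itself. As in
\cite[Section 10]{LNZ}, we compare the moduli of parallel cylinders.

\begin{lemma}\label{Lcyl}
For $b$ large, the unfolding of $(1,b,3b+1)$ has three parallel cylinders whose
moduli are linearly independent over $\Q$.
\end{lemma}

\begin{proof}
Put $\vartheta=\pi/n$ and $\beta=b\vartheta$, so that $\vartheta+2\beta=\pi/2$.
The $2n$ copies of the triangle about its first vertex form a star-shaped
polygon with vertices
\[
 C_j=\sin\beta\,\exp\bigl(i(\beta+2j\vartheta)\bigr),\qquad
 B_j=\cos\beta\,\exp\bigl(i(\beta+(2j+1)\vartheta)\bigr).
\]
This polygon contains the disc of radius $\sin\beta$. It is symmetric under
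reflection in the vertical axis, which we denote by a star. The vectors
$B_j-C_j$ and $B_j-C_{j+1}$ have length $\sin\vartheta$, and arguments
$\pi/2+2j\vartheta$ and $(2j+1)\vartheta$ respectively. The vertical side
$C_0B_0$ is glued to $C_0^*B_0^*$. Rotating, we see that $C_jB_j$ is glued to
$C_{-j}^*B_{-j}^*$.

Let $j\in\{0,1,2\}$. A horizontal line just above $C_j^*C_j$ leaves through
$C_jB_j$, and continues the same distance above $C_{-j}^*C_{-j}$. It closes up
with length $2\cos\vartheta\cos2j\vartheta$, or half of this if $j=0$. Raise the
line until it meets a vertex. Now $B_j$ and $B_{-j}$ lie
$\sin\vartheta\cos2j\vartheta$ above $C_j$ and $C_{-j}$, the vertex $C_{j+1}$
is lower than $B_j$, and for $j>0$ the vertex $C_{1-j}$ is higher than
$B_{-j}$. So the first vertices met are $C_{j+1}$ and its mirror image.

The $C_j$ are zeros of $\omega$. We have therefore found a maximal cylinder, of
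height $\sin\vartheta\,(\cos2j\vartheta-\sin(2j+1)\vartheta)$. Up to a rational
factor, its modulus is
\[
 \sin\vartheta\,\Bigl(\frac{1-\sin\vartheta}{\cos\vartheta}-\tan2j\vartheta\Bigr).
\]
The functions $(1-\sin\vartheta)/\cos\vartheta$, $\tan2\vartheta$ and
$\tan4\vartheta$ are linearly independent, as their poles show. A rational
relation among the three moduli would thus give a non-zero polynomial of
bounded degree over $\Q(i)$ vanishing at $\exp(\pi i/n)$. This is impossible
for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tmain}]
It remains to rule out the triangles \eqref{list}, under the assumption
\eqref{thin}. For each of them, $\Phi$ contains all odd integers in $(0,n/6)$,
and $\|R/n\|\le\langle R\rangle$ for even $R$. So if $S\ne\{\pm1\}$, then $S$
contains an odd integer $r>1$ with $r/n$ negligible. If $r\le L$, this
contradicts Lemma~\ref{Lsmall}(i). If $r>L$, then every $p\in\Pi$ is an ascent
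of $1+r$, contrary to Lemma~\ref{Lsmall}(ii). Hence $\dim\pr(T)=2$.

In the first two families, every vertex with $a_i\nmid n$ has $n_i$ even. Thus
$\ker\pr$ contains no odd character, and $\dim T=2$. The orbit is therefore
closed, and we have a lattice triangle, by Smillie's theorem (see~\cite{SW}).
But there are only three acute scalene lattice triangles~\cite{KS,Puchta}. Also,
a lattice triangle with an angle of at least $3\pi/4$ is $(1,1,n-2)$ or
$(1,2,n-3)$, by \cite[Theorem 1.1]{LNZ}. This disposes of both families.

In the third family $n=4b+2$, and the only odd residue that is not regular is
$n/2$. So $\dim(T\cap\ker\pr)\le1$. When $\dim\pr(T)=2$, every direction that
contains a cylinder is a union of cylinders and saddle connections, by a theorem
of Wright~\cite{WrCyl}. We apply this to the direction in Lemma~\ref{Lcyl}.

Shearing in that direction twists each cylinder at a rate equal to its modulus.
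By Kronecker's theorem, the closure of the resulting path is a torus of twists
in $\cM$ of dimension at least $3$. The image of its tangent space in $H^1(X)$
is spanned by combinations of the duals of disjoint curves, and so is isotropic.
As $\pr(T)$ is a symplectic plane, this image has dimension at most $1$. The
torus therefore has dimension at most $2$, and this contradiction completes the
proof.
\end{proof}

The proof of Lemma~\ref{Lchain} makes no assumption on $n$, so the lemma can be
tried on any given triangle.

\begin{question}
Which triangles are the finitely many exceptions to Theorem~\ref{Tmain}? Is
there one whose denominator exceeds that of the triangle $(3,4,13)$ studied
in~\cite{DR}?
\end{question}

\appendix
\section{}

Here we prove Lemma~\ref{LK}, following the Fourier argument in the appendix
of~\cite{BJR}. The Ramanujan sums used there are replaced by more general
exponential sums. (Short relations also control the discrepancy estimates
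in~\cite{Paucity}.)

Write $\widehat f(\xi)=\sum_sf(s)\ee(s\xi/n)$, and let $\ord\xi$ be the additive
order of $\xi\in\Z_n$. If $\chi$ is a Dirichlet character modulo $n$ of
conductor $d$, then $\widehat\chi(\xi)=0$ unless $d\mid\ord\xi$, and in that
case $|\widehat\chi(\xi)|\le\sqrt d\,\varphi(n)/\varphi(\ord\xi)$; see
\cite[Section 9.2]{MV}. Thus
\begin{equation}\label{gauss}
 |\widehat\chi(\xi)|\lesssim n\max(d,\ord\xi)^{-1/2}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{LK}]
We first check that, uniformly in $\xi$,
\begin{equation}\label{smooth}
 |A|\gtrsim n,\qquad |\widehat{1_A}(\xi)|\lesssim n(\ord\xi)^{-1/2}.
\end{equation}

In case (i), let $\nu$ be the number of primes dividing $n$, so that
$3^\nu\lesssim1$. At each such prime not dividing $q$, at most two classes are
excluded and at least one is allowed. Hence $|A|\ge n/(3^\nu q)$. By
inclusion--exclusion, $1_A$ is a signed sum of at most $3^\nu$ indicator
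functions of residue classes modulo divisors of $n$. The transform of a class
modulo $d$ vanishes unless $\ord\xi\mid d$, and then has modulus $n/d$. This
gives \eqref{smooth}.

In case (ii), $1_{H'}$ is an average of Dirichlet characters, so \eqref{gauss}
gives \eqref{smooth} for $H'$. The map $h\mapsto r_0h$ from $H'$ to $A$ has
fibres of a constant size $k\le\gcd(r_0,n)$. Thus
$\widehat{1_A}(\xi)=\widehat{1_{H'}}(r_0\xi)/k$. Since
$\ord(r_0\xi)\gtrsim\ord\xi$, we again obtain \eqref{smooth}.

We may assume that $\eps<1$. Put $\delta=\eps/2$, and define
\[
 f(y)=\prod_{i=1}^2\max(0,1-\|y_i\|/\delta),\qquad y\in\T.
\]
Then $0\le f\le1$, and $f(y)=0$ unless $\|y\|<\eps$. The Fourier coefficients
$f_\lambda$ are non-negative, and satisfy $f_0=\delta^2$, $\sum f_\lambda=1$ and
$\sum_{|\lambda|>M}f_\lambda=O(1/(\delta M))$. We have
\[
 \sum_{s\in A}f(s\ga-x)
 =\sum_{\lambda\in\Z^2}f_\lambda\sum_{s\in A}\ee\bigl(\lambda\cdot(s\ga-x)\bigr).
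\]

If $\lambda$ vanishes on $\Gamma$, then the inner sum is $|A|$. These terms
contribute at least $\delta^2|A|\gtrsim n$. The other terms with
$|\lambda|>n^{c/2}$ contribute $\lesssim n^{1-c/2}$ in modulus, where $c$ is as
in \eqref{gap}. For each remaining $\lambda$, put
$\xi=\lambda_1a_1+\lambda_2a_2$. Then $(\ord\xi)\lambda$ is a relation that does
not vanish on $\Gamma$, so $\ord\xi\ge n^{c/2}$. By \eqref{smooth}, these terms
contribute $\lesssim n^{1-c/4}$ in modulus. The whole sum is therefore
$\gtrsim n$, and the lemma follows.
\end{proof}

\end{document}
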